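\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[a4paper,margin=2.8cm]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}^2}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ddt}{\frac{d}{dt}}

\title{Global regularity for two dimensional compressible flows\\
with linearly growing bulk viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the compressible Navier--Stokes system on the two dimensional
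torus, with pressure $\rho^\gamma$, constant shear viscosity and bulk viscosity
$\lambda(\rho)=b\rho^\beta$. We prove that smooth data of any size with positive
density generate a global smooth solution whenever $\beta\ge1$ and $\gamma\ge1$.
This was shown by Vaigant and Kazhikhov for $\beta>3$ and by Huang and Li for
$\beta>4/3$. The result follows from an Osgood type condition on $\lambda$, which
also admits some laws of sublinear growth. Our upper bound for the density does
not depend on its infimum, and it yields global strong solutions in the presence
of vacuum.
\end{abstract}

\section{Introduction}

This paper concerns the global regularity of large solutions to the system
\begin{equation}\label{NS}
\begin{cases}
\partial_t\rho+\dv(\rho u)=0,\\[1mm]
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla P(\rho)
=\mu\Delta u+\nabla\big((\mu+\lambda(\rho))\dv u\big),\\[1mm]
\rho(\cdot,0)=\rho_0,\qquad (\rho u)(\cdot,0)=\rho_0u_0,
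\end{cases}
\end{equation}
on $\T=\mathbb{R}^2/\mathbb{Z}^2$. Here $\rho\ge0$ is the density, $u$ is the
velocity, $\mu>0$ is a constant and $P(\rho)=\rho^\gamma$ with $\gamma\ge1$.

When $\lambda$ is constant, global solutions are known to exist near an
equilibrium \cite{MN,Hoff} and in the class of weak solutions \cite{Lions,FNP}.
In three dimensions smooth solutions may implode \cite{MRRS}. In 1995 Vaigant and
Kazhikhov \cite{VK} discovered that in two dimensions no restriction on the size
of the data is needed if
\[
\lambda(\rho)=b\rho^\beta,\qquad b>0,
\]
and $\beta>3$. Weak solutions of their model were studied by Perepelitsa
\cite{Per}, and vacuum was admitted by Jiu, Wang and Xin \cite{JWX}.

The closest result to ours is due to Huang and Li \cite{HL16}, who reached
\[
\beta>\frac43,\qquad \gamma>1.
\]
The same bound was then obtained in the plane \cite{HL22,JWX2} and in bounded
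domains \cite{FLL}. On the other hand, the argument of \cite{VK} bounds the
density in every $L^p$, $p<\infty$, as soon as $\beta>1$. This points to
$\beta=1$ as the limit of the theory, and the range $1<\beta\le4/3$ was left as
an open problem in \cite{HL16}. Smaller exponents have been reached under radial
symmetry, see \cite{HSYY} for $\beta>1$ and \cite{HMN} for a free boundary
problem with $\beta=1$. To the best of our knowledge, for general data the
problem has remained open.

We solve it here, including the endpoint $\beta=1$. The viscous operator in
\eqref{NS} is not uniformly elliptic. Setting
\[
\nu(s):=2\mu+\lambda(s),
\]
its ellipticity ratio is $\nu(\rho)/\mu$, which grows with the very quantity that
has to be bounded. Eleuteri and Passarelli di Napoli \cite{EP} meet a similar
situation in the Lipschitz regularity of non autonomous variational integrals.
They keep the unknown supremum as a parameter in all the estimates and cut the
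coefficient at a level which depends on it. The part above the level is
reabsorbed, and the price of the remaining part is compared with the supremum
through a single balance condition. Our argument has a similar structure. Our cut is made in
frequency rather than in amplitude, and it is applied to the effective viscous
flux
\begin{equation}\label{defF}
F:=\nu(\rho)\dv u-P(\rho).
\end{equation}

We now list our hypotheses. We assume that
$\lambda\in C^1([0,\infty))\cap C^\infty((0,\infty))$ is nonnegative and that,
for some $\Lambda\ge1$ and all $s\ge0$,
\begin{gather}
s\,|\lambda'(s)|\le\Lambda\,\nu(s),\tag{V1}\\
s\le\Lambda\,\nu(s)\log^{1/4}(e+s).\tag{V2}
\end{gather}
The balance between the viscosity and the inertia of the fluid is expressed by
\begin{equation}
\int_2^\infty\frac{\nu(s)}{s^2\log s}\,ds=+\infty.\tag{V3}
\end{equation}
To explain (V3), let
\begin{equation}\label{deftheta}
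\theta(s):=\int_1^s\frac{\nu(r)}{r}\,dr .
\end{equation}
Along a particle path, $\theta(\rho)$ grows at most like
$\int_0^t\|F\|_{L^\infty}$. We will show that, in order to double and reach a
large value $y$, this integral needs an amount of dissipation comparable at least to
\begin{equation}\label{price}
\frac{y}{\theta^{-1}(y)\log y}.
\end{equation}
Condition (V3) ensures that these amounts are not summable along $y=2^j$, while the
total dissipation is finite.

Our main result is the following.

\begin{theorem}\label{main}
Assume {\rm(V1)--(V3)} and $\gamma\ge1$. For all $\rho_0,u_0\in C^\infty(\T)$
with $\rho_0>0$, problem \eqref{NS} has a unique smooth solution with positive
density on $\T\times[0,\infty)$. Moreover, if
\begin{equation}\label{data}
\|\rho_0\|_{L^\infty}+\|u_0\|_{H^1}+\Big(\int_{\T}\rho_0\,dx\Big)^{-1}\le M_0,
\end{equation}
then for every $T>0$ we have
\begin{equation}\label{mainest}
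\frac1C\min_{\T}\rho_0\le\rho\le C\quad\text{on }\T\times[0,T],\qquad
\sup_{[0,T]}\|u\|_{H^1}+\int_0^T\|F\|_{L^\infty}\,dt\le C,
\end{equation}
with $C$ depending only on $T,\mu,\gamma,M_0$ and the function $\lambda$. In
particular, this holds for $\lambda(\rho)=b\rho^\beta$ with any $b>0$ and
$\beta\ge1$.
\end{theorem}

Since $C$ does not depend on $\min\rho_0$, we can also treat vacuum.

\begin{definition}\label{defstrong}
Let $2<q<\infty$. A pair $(\rho,u)$ is a global strong solution of \eqref{NS} if,
for all $0<\tau<T$,
\begin{gather*}
0\le\rho\in C(\T\times[0,T])\cap L^\infty(0,T;W^{1,q}),\qquad
\partial_t\rho\in L^\infty(0,T;L^2),\\
u\in L^\infty(0,T;H^1)\cap L^1(0,T;W^{2,q}),\qquad
\partial_tu\in L^2(\tau,T;L^2),\qquad \rho u\in C([0,T];H^{-1}),
\end{gather*}
the equations hold almost everywhere, and the initial data are attained.
\end{definition}

\begin{theorem}\label{vacuum}
Assume {\rm(V1)--(V3)} and $\gamma\ge1$. Let $2<q<\infty$,
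$0\le\rho_0\in W^{1,q}(\T)$, $\rho_0\not\equiv0$, and $u_0\in H^1(\T)$. Then
\eqref{NS} has a global strong solution.
\end{theorem}

The proof has four stages.
\begin{itemize}
\item We bound $\rho$ in every $L^p$, $p<\infty$. We start from an identity of
\cite{VK}. For $\beta=1$ the resulting inequality loses integrability, and we
close it by iterating on the exponent.
\item We derive two energy inequalities for the material derivative of $u$, of
the kind introduced by Hoff \cite{Hoff}. The second one contains a large power of
the unknown supremum of the density.
\item We cut $F$ at two frequencies which depend on this supremum, and obtain
\eqref{price} and the a priori estimate.
\item We continue smooth solutions for all times and approximate data with
vacuum.
\end{itemize}
The third stage contains the main new point. Following \cite{Des,Per,HL16}, we
use the first energy inequality in logarithmic form. The second one is usually
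invoked only after the density has been bounded. We use it beforehand, again in
logarithmic form, to absorb the high frequencies of $F$. Its large constant
affects only the position of the cut. The ratio of the two cutting frequencies is
then a power of the supremum, whatever the size of $\nabla u$, and an inequality
of Brezis--Gallou\"et type \cite{BG} turns this power into the logarithm in
\eqref{price}.

\section{Comparison with the known cases}

We examine what (V1)--(V3) mean for some model viscosities.

\begin{enumerate}
\item {\bf Superlinear powers.} Let $\lambda(s)=bs^\beta$ with $\beta>1$. The
three assumptions hold, $\theta^{-1}(y)\approx y^{1/\beta}$, and the quantity
\eqref{price} tends to infinity. We recover the existence of global solutions on
the torus for $\beta>3$ \cite{VK,JWX} and for $\beta>4/3$ \cite{HL16}, and we
cover the remaining range $1<\beta\le4/3$. In \cite{HL16} the density is bounded
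through the $L^\infty$ norm of the commutator $G$ in \eqref{VKid} below. We use
this commutator only in $L^p$ with $p$ finite.

\item {\bf The linear law.} Let $\lambda(s)=bs$, where $b>0$ may be arbitrarily
small. Then $\theta^{-1}(y)\approx y$, and the $j$-th doubling costs $c/j$.
Regularity comes from the divergence of the harmonic series. This case is not
covered by the $L^p$ estimate of \cite{VK}, which requires $\beta>1$.

\item {\bf Sublinear laws.} The function
\[
\lambda(s)=\frac{s}{\log\log(e^e+s)}
\]
satisfies (V1)--(V3), although $\lambda(s)/s\to0$ as $s\to\infty$. Linear growth
is therefore not necessary for global regularity.

\item {\bf Powers below one.} If $\lambda(s)=bs^\beta$ with $0\le\beta<1$, the
amounts \eqref{price} are summable and our argument gives no conclusion. We make
no claim in this range, which contains the case of constant viscosities. Nor do
we claim that (V3) is necessary.
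\end{enumerate}

\section{Preliminary results}

Integrals without a domain are taken over $\T$, which has measure one. We write
$\|\cdot\|_p$ for the norm of $L^p(\T)$ and $\bar v=\int v$. The letters $C,c$
stand for positive constants depending only on $\mu,\gamma,\lambda,M_0$, on an
upper bound for $T$, and on the fixed exponents under consideration.

We will use the following classical facts.

\smallskip
\noindent(a) \emph{Trudinger's inequality} \cite{Tru}. With an absolute constant
$C$,
\begin{equation}\label{trud}
\|v\|_p\le C\sqrt p\,\|v\|_{H^1}\qquad\text{for all }2\le p<\infty .
\end{equation}

\noindent(b) \emph{The commutator theorem} \cite{CRW}. Let
$\mathcal R_{ij}=\partial_i\partial_j\Delta^{-1}$, where $\Delta^{-1}$ discards
the mean. Since $H^1(\T)\subset BMO$, for $1<p<\infty$ we have
\begin{equation}\label{CRW}
\|v\,\mathcal R_{ij}h-\mathcal R_{ij}(vh)\|_p\le C_p\|\nabla v\|_2\|h\|_p ,
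\end{equation}
and $C_p$ is bounded on compact subsets of $(1,\infty)$.

\smallskip
\noindent(c) \emph{The Beale--Kato--Majda inequality} \cite{BKM}, in the form
used in \cite{HL16}. For $2<q<\infty$,
\begin{equation}\label{BKM}
\|\nabla v\|_\infty\le C_q\big(1+\|\dv v\|_\infty+\|\curl v\|_\infty\big)
\log\big(e+\|\nabla^2v\|_q\big).
\end{equation}

\noindent(d) \emph{Local existence} (see \cite{VH,MN}; the energy method applies
equally to periodic data). For smooth data with $\rho_0>0$, problem \eqref{NS}
has a unique smooth solution with positive density on a maximal interval
$[0,T^*)$. If $T^*<\infty$, then
$\|1/\rho\|_\infty+\|\rho\|_{H^k}+\|u\|_{H^k}$ is unbounded on $[0,T^*)$ for some
$k$.

\smallskip
As $\nu\ge2\mu$, the function $\theta$ in \eqref{deftheta} is an increasing
bijection from $(0,\infty)$ onto $\mathbb R$. We set
$w(s):=1+\max\{\theta(s),0\}$.

\begin{lemma}\label{lemw}
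For all $s>0$ and $\delta\in(0,1]$,
\begin{equation}\label{wprop}
\nu(s)\le Cw(s),\qquad w(s)\le C(1+s)^\Lambda,\qquad
s\le C\delta^{-1/4}w(s)^{1+\delta},
\end{equation}
with $C$ independent of $\delta$.
\end{lemma}

\begin{proof}
By (V1), $\log\nu$ is a $\Lambda$-Lipschitz function of $\log s$. Hence
$\nu(s)\le\nu(1)s^\Lambda$ for $s\ge1$, and
$\theta(s)\ge\int_{s/2}^s\nu(r)r^{-1}dr\ge c\,\nu(s)$ for $s\ge2$. This proves the
first two bounds. By (V2) we then have $s\le Cw(s)\log^{1/4}(e+s)$, and in
particular $s\le Cw(s)^2$. Thus
$\log(e+s)\le C(1+\log w(s))\le C\delta^{-1}w(s)^{4\delta}$, which gives the third
bound.
\end{proof}

The next lemma is a variant of the inequality in \cite{BG}, in which both cutting
frequencies, $N$ and $1/r$, are left free.

\begin{lemma}\label{split}
Let $v$ and $h$ be smooth on $\T$, with $\Delta v=\dv h$. Let $N>0$,
$0<r\le e^{-4}$ and $p=\log(1/r)$. Then, with an absolute constant $C$,
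\begin{equation}\label{splitineq}
\|v\|_\infty\le|\bar v|+CN\|v\|_2
+C\|h\|_2\log^{1/2}\Big(e+\frac1{Nr}\Big)+Cr\|h\|_p .
\end{equation}
\end{lemma}

\begin{proof}
We write
\[
v=e^{r^2\Delta}v-\int_0^{r^2}e^{s\Delta}\dv h\,ds .
\]
For $s\le1$, the gradient of the periodic heat kernel has $L^1$ norm at most
$Cs^{-1/2}$ and $L^\infty$ norm at most $Cs^{-3/2}$. Its $L^{p/(p-1)}$ norm is
therefore at most $Cs^{-1/2-1/p}$. Since $p\ge4$ and $r^{-2/p}=e^2$, the integral
is bounded by $Cr^{1-2/p}\|h\|_p\le Cr\|h\|_p$.

Next we expand $e^{r^2\Delta}v$ in Fourier series. The zero mode is $\bar v$.
There are at most $CN^2$ modes with $0<|k|\le N$, and they contribute at most
$CN\|v\|_2$. For $|k|>N$ we use $2\pi|k||\hat v(k)|\le|\hat h(k)|$ and the
Cauchy--Schwarz inequality, together with
\[
\sum_{|k|>N}\frac{e^{-8\pi^2r^2|k|^2}}{|k|^2}
\le C\sum_{j\ge0}e^{-8\pi^2(2^jNr)^2}\le C\log\Big(e+\frac1{Nr}\Big).\qedhere
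\]
\end{proof}

\subsection{The effective flux and the energy}

From here to the end of Section \ref{secapriori}, $(\rho,u)$ is a smooth solution
of \eqref{NS} on $\T\times[0,T]$ with $\rho>0$, whose data satisfy \eqref{data}.
We abbreviate $\nu=\nu(\rho)$, $P=P(\rho)$, and similarly for $\theta$ and $w$.
We set
\[
\DD=\partial_t+u\cdot\nabla,\qquad \dot u=\DD u,\qquad \sd=\dv u,\qquad
\omega=\curl u=\partial_1u_2-\partial_2u_1 .
\]
With $\nabla^\perp=(-\partial_2,\partial_1)$ and $F$ as in \eqref{defF}, the
system gives
\begin{gather}
\rho\dot u=\nabla F+\mu\nabla^\perp\omega,\label{mom}\\
\DD\rho=-\rho\sd,\qquad \DD\theta=-F-P.\label{transp}
\end{gather}
In particular $\Delta F=\dv(\rho\dot u)$ and, for $1<q<\infty$,
\begin{equation}\label{ell}
\|\nabla F\|_q+\|\nabla\omega\|_q\le C\|\rho\dot u\|_q,\qquad
\|\nabla u\|_q\le C(\|\sd\|_q+\|\omega\|_q).
\end{equation}

The mass $\int\rho$ is conserved. Let $\Pi(s)=s^\gamma/(\gamma-1)$ if $\gamma>1$
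and $\Pi(s)=s\log s-s+1$ if $\gamma=1$. The energy identity
\[
\ddt\int\Big(\frac12\rho|u|^2+\Pi(\rho)\Big)+\int(\mu\omega^2+\nu\sd^2)=0
\]
implies
\begin{equation}\label{energy}
\sup_{[0,T]}\int\big(\rho|u|^2+P+\rho\log(e+\rho)\big)+\int_0^T\fa\,dt\le C,
\qquad \fa(t):=1+\int(\mu\omega^2+\nu\sd^2).
\end{equation}

We also need the weighted Poincar\'e inequality
\begin{equation}\label{poinc}
\|v\|_{H^1}\le C\big(\|\nabla v\|_2+\|\sqrt\rho\,v\|_2\big).
\end{equation}
To prove it for a nonconstant $v$, put $z=|v-\bar v|/\|\nabla v\|_2$. By
\eqref{trud} we have $\int e^z\le C$, and so
$\int\rho z\le\int\rho\log(e+\rho)+\int e^z\le C$. Hence
\[
|\bar v|\int\rho\le\int\rho|v|+\int\rho|v-\bar v|
\le C\|\sqrt\rho\,v\|_2+C\|\nabla v\|_2,
\]
and \eqref{poinc} follows. Taking $v=u$ we get $\|u\|_{H^1}^2\le C\fa$.

\section{Higher integrability of the density}

In this section we extend the $L^p$ estimate of \cite{VK} to viscosities which
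satisfy only (V1) and (V2). The iteration at the end of the proof is of the kind
used for the abstract Cauchy--Kowalewski theorem \cite{Nir}.

\begin{proposition}\label{Lp}
For every $p<\infty$ we have $\sup_{[0,T]}\|\rho\|_p\le C$.
\end{proposition}

\begin{proof}
Fix $p_0\ge4$ and let $p\in[p_0,p_0+1]$. All the constants below are uniform for
$p$ in this interval. Define
\[
J_p(t):=1+\int\rho\,w^p,
\]
which is nondecreasing in $p$. By \eqref{wprop} with $\delta=1/p$ we have
$\rho^{p-1}\le Cw^p$, so that
\begin{equation}\label{rhoJ}
\|\rho\|_p^p\le CJ_p .
\end{equation}
It is therefore enough to bound $J_{p_0}$.

Let $\psi=\Delta^{-1}\dv(\rho u)$. Applying $\Delta^{-1}\dv$ to the momentum
equation we find $\partial_t\psi+\mathcal R_{ij}(\rho u_iu_j)=F-\bar F$, with
summation over repeated indices. Together with \eqref{transp}, this gives the
identity of Vaigant and Kazhikhov,
\begin{equation}\label{VKid}
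\DD(\theta+\psi)+P=G-\bar F,\qquad
G:=u_i\mathcal R_{ij}(\rho u_j)-\mathcal R_{ij}(\rho u_iu_j).
\end{equation}
Set $f=\max\{\theta+\psi,0\}$. The Sobolev inequality and \eqref{energy} yield
\[
\|\psi\|_{2p}\le C\|\rho u\|_{\frac{2p}{p+1}}
\le C\|\rho\|_p^{1/2}\|\sqrt\rho\,u\|_2\le C\|\rho\|_p^{1/2}.
\]
Hence, by \eqref{rhoJ} and since $p\ge4$,
\[
\int\rho|\psi|^p\le\|\rho\|_2\|\psi\|_{2p}^p\le CJ_p^{\frac1p+\frac12}
\le CJ_p^{3/4}.
\]
As $|1+f-w|\le|\psi|$, it follows that
\begin{equation}\label{equiv}
cJ_p\le1+\int\rho f^p\le CJ_p .
\end{equation}
From \eqref{VKid}, $P\ge0$ and H\"older's inequality we obtain
\begin{equation}\label{dtf}
\ddt\int\rho f^p\le p\int\rho f^{p-1}(|G|+|\bar F|)
\le CJ_p^{1-\frac1p}\Big[\Big(\int\rho|G|^p\Big)^{\frac1p}+|\bar F|\Big].
\end{equation}
Since $w=1$ where $\rho\le1$, Lemma \ref{lemw} gives
$\|\nu\|_1\le C(1+\int\rho w)\le CJ_p^{1/p}$. Therefore
\begin{equation}\label{meanF}
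|\bar F|\le\|\nu\|_1^{1/2}\fa^{1/2}+\|P\|_1\le C\fa J_p^{1/p}.
\end{equation}

To estimate $G$, let $\varepsilon\in(0,1]$ and $\delta=\varepsilon/(p+2)$. We use
\eqref{CRW}, H\"older's inequality, and \eqref{trud} with the exponent
$(p+1)(p+1+\delta)/\delta$, and get
\[
\|G\|_{p+1}\le C\|\nabla u\|_2\|\rho u\|_{p+1}
\le C\delta^{-1/2}\fa\,\|\rho\|_{p+1+\delta}.
\]
Moreover $(p+\delta)(1+\delta)\le p+\varepsilon$ and $\delta^{-\delta}\le C$, so
that \eqref{wprop} implies
\[
\|\rho\|_{p+1+\delta}^{p+1}\le1+\int\rho\,\rho^{p+\delta}
\le C\delta^{-p/4}J_{p+\varepsilon}.
\]
Consequently
\[
\Big(\int\rho|G|^p\Big)^{\frac1p}\le\|\rho\|_{p+1}^{1/p}\|G\|_{p+1}
\le C\varepsilon^{-3/4}\fa\,J_{p+\varepsilon}^{1/p}.
\]
We insert this bound and \eqref{meanF} in \eqref{dtf} and integrate in time. By
\eqref{equiv} we arrive at
\begin{equation}\label{losing}
J_p(t)\le C+C\varepsilon^{-3/4}\int_0^t\fa\,J_{p+\varepsilon}\,ds,
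\end{equation}
with $C$ independent of $p\in[p_0,p_0+1]$ and of $\varepsilon\in(0,1]$.

Choose $\varepsilon_i=\varepsilon_*i^{-7/6}$, $i\ge1$, with $\varepsilon_*$ such
that $\sum_i\varepsilon_i=1$, and set $p_i=p_{i-1}+\varepsilon_i$. Then
\eqref{losing} gives
\[
J_{p_{i-1}}(t)\le C_1+C_1\,i^{7/8}\int_0^t\fa\,J_{p_i}\,ds ,
\]
with $C_1$ independent of $i$. Let $\mathcal A=\int_0^T\fa\,dt$. The $i$-fold
iterated integral of $\fa$ is at most $\mathcal A^i/i!$, so after $n$ steps
\[
J_{p_0}(t)\le C_1\sum_{i=0}^{n-1}\frac{(C_1\mathcal A)^i}{(i!)^{1/8}}
+\frac{(C_1\mathcal A)^n}{(n!)^{1/8}}\sup_{[0,T]}J_{p_0+1}.
\]
The last supremum is finite because the solution is smooth. Letting $n\to\infty$
and recalling \eqref{energy}, we conclude that $J_{p_0}\le C$.
\end{proof}

\section{Two energy type inequalities}

We introduce the quantities
\[
A^2:=1+\int\Big(\mu\omega^2+\frac{F^2}{\nu}\Big),\qquad
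B:=\|\sqrt\rho\,\dot u\|_2,\qquad Q:=\|\nabla\dot u\|_2,\qquad W:=\|w\|_\infty .
\]
Proposition \ref{Lp} and Lemma \ref{lemw} give $\|P\|_4+\|\nu\|_1\le C$. Since
$F=\nu\sd-P$, it follows that $c\fa\le A^2\le C\fa$. Thus
\begin{equation}\label{Abasic}
A(0)\le C,\qquad\int_0^TA^2\,dt\le C,\qquad \|u\|_{H^1}+|\bar F|\le CA .
\end{equation}
Lemma \ref{lemw} also gives
\begin{equation}\label{Wbasic}
\|\nu\|_\infty\le CW,\qquad\|\rho\|_\infty\le CW^2,\qquad\|F\|_2^2\le CWA^2 .
\end{equation}
The computations that follow are those of \cite{Hoff,VK,HL16}. We carry them out
because we need the precise dependence on $\|F\|_\infty$ and on $W$. They rest on
the identities
\begin{equation}\label{divcurl}
\dv\dot u=\DD\sd+\partial_iu_j\,\partial_ju_i,\qquad
\curl\dot u=\DD\omega+\omega\sd .
\end{equation}

\begin{lemma}\label{first}
On $[0,T]$ we have
\begin{equation}\label{firstineq}
\ddt A^2+2B^2\le C\|F\|_\infty A^2 .
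\end{equation}
\end{lemma}

\begin{proof}
Multiplying \eqref{mom} by $\dot u$ we get
$B^2=-\int F\dv\dot u-\mu\int\omega\curl\dot u$. We use \eqref{divcurl} and the
formula $\int\DD v=\ddt\int v-\int v\,\sd$. First,
\[
\int\omega\curl\dot u=\frac12\ddt\int\omega^2+\frac12\int\omega^2\sd .
\]
Next, since $\sd=(F+P)/\nu$ and $\DD\rho=-\rho\sd$,
\[
\int F\,\DD\sd=\frac12\ddt\int\frac{F^2}\nu
-\frac12\int F^2\sd\Big(\frac\rho\nu\Big)'-\int F\sd\,\rho\Big(\frac P\nu\Big)',
\]
where the primes denote derivatives with respect to $\rho$. Therefore
\[
\frac12\ddt A^2+B^2=-\frac\mu2\int\omega^2\sd-\int F\,\partial_iu_j\partial_ju_i
+\frac12\int F^2\sd\Big(\frac\rho\nu\Big)'+\int F\sd\,\rho\Big(\frac P\nu\Big)'.
\]
In the first integral we use $-\sd\le|F|/\nu$, which holds because $P\ge0$. By
(V1) we have $|(\rho/\nu)'|\le C/\nu$ and $|\rho(P/\nu)'|\le CP/\nu$. The right
hand side is thus at most
\[
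C\|F\|_\infty\int\Big(|\nabla u|^2+|\sd|\,\frac{|F|+P}{\nu}\Big)
\le C\|F\|_\infty A^2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{second}
On $[0,T]$ we have
\begin{gather}
\|\nabla u\|_4^4\le CW^4A^2(A^2+B^2),\label{L4}\\
\ddt B^2+\mu Q^2\le CW^6A^2(A^2+B^2).\label{secondineq}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{ell} and \eqref{Wbasic}, $\|\nabla F\|_2+\|\nabla\omega\|_2\le CWB$ and
$\|F\|_2^2+\|\omega\|_2^2\le CWA^2$. Moreover
$\|\nabla u\|_4\le C(\|F\|_4+\|P\|_4+\|\omega\|_4)$. Hence \eqref{L4} follows from
Ladyzhenskaya's inequality $\|v\|_4^4\le C\|v\|_2^2\|v\|_{H^1}^2$.

For a scalar function $v$,
\[
\partial_t\partial_jv+\dv(u\,\partial_jv)
=\partial_j(\DD v+v\,\sd)-\partial_k(v\,\partial_ju_k).
\]
We apply $\partial_t+\dv(u\,\cdot)$ to each component of \eqref{mom}. The left
hand side becomes $\rho\DD\dot u$. Multiplying by $\dot u$ and integrating by
parts, we obtain
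\[
\frac12\ddt B^2\le-\int\DD F\,\dv\dot u-\mu\int\DD\omega\,\curl\dot u
+C\int(|F|+|\omega|)|\nabla u||\nabla\dot u| .
\]
Now $\DD F=\nu\,\DD\sd-\rho\lambda'(\rho)\sd^2+\gamma P\sd$. By \eqref{divcurl}
and (V1),
\[
|\DD F-\nu\dv\dot u|+|\DD\omega-\curl\dot u|+(|F|+|\omega|)|\nabla u|
\le C\big(\nu|\nabla u|^2+P|\nabla u|\big).
\]
Since $\int\nu(\dv\dot u)^2+\mu(\curl\dot u)^2\ge\mu Q^2$, Young's inequality
gives
\[
\ddt B^2+\mu Q^2\le CW^2\|\nabla u\|_4^4+C\|P\|_4^2\|\nabla u\|_4^2
\le CW^2\big(1+\|\nabla u\|_4^4\big).
\]
Together with \eqref{L4}, this is \eqref{secondineq}.
\end{proof}

\section{The a priori estimate}\label{secapriori}

We now bound the density. This is the only place where (V3) is used. We set
\[
\sigma(t):=\min\{1,t\},\qquad \ell(t):=1+\log\frac1{\sigma(t)},
\]
and note that $\sigma\ell\le1$.

\begin{theorem}\label{apriori}
Let $(\rho,u)$ be a smooth solution of \eqref{NS} on $\T\times[0,T]$ with
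$\rho>0$, under the assumptions {\rm(V1)--(V3)} and \eqref{data}. Then
\begin{equation}\label{aprioriest}
\sup_{[0,T]}\big(\|\rho\|_\infty+A^2+\sigma B^2\big)
+\int_0^T\big(\|F\|_\infty+B^2+\sigma Q^2\big)\,dt\le C .
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: reduction to one quantity.} For a constant $K\ge4$, let
\[
Y(t):=K\Big(1+\int_0^t\|F\|_\infty\,ds\Big).
\]
We integrate $\DD\theta\le|F|$ along particle paths. We also divide
\eqref{firstineq} by $A^2$ and integrate in time. This shows that $K$ can be
fixed, depending only on the data, so that
\begin{equation}\label{Ycontrols}
W(t)\le Y(t),\qquad \|\rho(t)\|_\infty\le\theta^{-1}(Y(t)),\qquad
\log A^2(t)+\int_0^t\frac{B^2}{A^2}\,ds\le Y(t).
\end{equation}
Let $Z:=A^2+\sigma B^2$. Since $0\le\sigma'\le1$, Lemmas \ref{first} and
\ref{second} give, for almost every $t$,
\[
Z'+B^2+\mu\sigma Q^2\le C\|F\|_\infty A^2+CY^6A^2Z .
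\]
We divide by $Z\ge A^2$ and integrate. As $Y$ is nondecreasing and $Z(0)=A^2(0)$,
we deduce from \eqref{Abasic} that
\begin{equation}\label{Zlog}
\log Z(t)+\int_0^t\frac{B^2+\mu\sigma Q^2}{Z}\,ds\le CY(t)^6 .
\end{equation}
By \eqref{Ycontrols} and \eqref{Zlog}, it suffices to prove that $Y(T)\le C$.

\medskip
\noindent\emph{Step 2: choice of the cuts.} Fix $0\le t'<t''\le T$ and put
$y:=Y(t'')\ge4$. At each time $t\in(0,t'']$ we apply Lemma \ref{split} with $v=F$,
$h=\rho\dot u$ and
\begin{equation}\label{cuts}
N=\frac{A}{\sqrt y},\qquad r=\frac{\sigma}{A\,y^{6}} .
\end{equation}
Note that $r\le4^{-6}<e^{-4}$. For the low frequencies, \eqref{Abasic} and
\eqref{Wbasic} give
\[
|\bar F|+N\|F\|_2\le CA^2 .
\]
For the intermediate frequencies, the factor $A$ cancels in the product $Nr$.
Indeed $1/(Nr)=y^{13/2}/\sigma$, and so
\[
\|\rho\dot u\|_2\log^{1/2}\Big(e+\frac1{Nr}\Big)
\le C\sqrt{\ell\,\theta^{-1}(y)\log y}\;B .
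\]
For the high frequencies, \eqref{Ycontrols} shows that
\[
p=\log\frac1r=\log\frac1\sigma+\log A+6\log y\le C\ell y .
\]
Hence, by \eqref{Wbasic}, \eqref{trud} and \eqref{poinc},
\[
r\|\rho\dot u\|_p\le Cr\,y^2\sqrt p\,(B+Q)
\le Cy^{-7/2}\,\frac{\sqrt\sigma\,(B+Q)}{A},
\]
where we used $\sigma\sqrt\ell\le\sqrt\sigma$. Collecting the three bounds, we
have on $(0,t'']$
\begin{equation}\label{Fsplit}
\|F\|_\infty\le CA^2+C\sqrt{\ell\,\theta^{-1}(y)\log y}\;B
+Cy^{-7/2}\,\frac{\sqrt\sigma\,(B+Q)}{A}.
\end{equation}

\medskip
\noindent\emph{Step 3: absorption of the high frequencies.} Since
$Z/A^2\le1+B^2/A^2$, estimates \eqref{Zlog} and \eqref{Ycontrols} yield
\[
\int_0^{t''}\frac{\sqrt\sigma\,(B+Q)}{A}\,dt
\le\Big(\int_0^{t''}\frac{\sigma(B+Q)^2}{Z}\,dt\Big)^{\frac12}
\Big(\int_0^{t''}\frac{Z}{A^2}\,dt\Big)^{\frac12}
\le Cy^3(T+y)^{\frac12}\le Cy^{7/2}.
\]
The integral of the last term in \eqref{Fsplit} is thus bounded independently of
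$y$. The same holds for the first term, by \eqref{Abasic}. For the middle term we
write $\sqrt\ell\,B=(B/A)\,\sqrt\ell\,A$ and use the Cauchy--Schwarz inequality
and \eqref{Ycontrols}. We obtain
\begin{equation}\label{key}
Y(t'')-Y(t')\le C_2+C_2\sqrt{y\,\theta^{-1}(y)\log y}\;
\Big(\int_{t'}^{t''}\ell A^2\,dt\Big)^{\frac12},\qquad y=Y(t''),
\end{equation}
with $C_2$ independent of $t'$ and $t''$.

\medskip
\noindent\emph{Step 4: conclusion.} Let $j_0$ be the least integer such that
$2^{j_0-1}\ge\max\{K,2C_2\}$, and let $n$ be the largest integer such that
$2^n\le Y(T)$. If $n\le j_0$, there is nothing to prove. Otherwise, for
$j_0-1\le j\le n$, let $t_j$ be the first time at which $Y=2^j$. These times exist
because $Y$ is continuous and $Y(0)=K$. Applying \eqref{key} on $[t_{j-1},t_j]$,
we find
\begin{equation}\label{cost}
\int_{t_{j-1}}^{t_j}\ell A^2\,dt\ge c\,\frac{2^j}{j\,\theta^{-1}(2^j)},
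\qquad j_0\le j\le n .
\end{equation}
On $[0,t_{j_0}]$ we have $A^2\le\exp(2^{j_0})\le C$. Hence \eqref{cost} with
$j=j_0$ gives $\int_0^{t_{j_0}}\ell\,dt\ge c$. Since $\ell$ is integrable near
$0$, this forces $t_{j_0}\ge c$, and so $\ell\le C$ on $[t_{j_0},T]$. Summing
\eqref{cost} over $j>j_0$ and using \eqref{Abasic}, we get
\begin{equation}\label{sum}
\sum_{j=j_0+1}^{n}\frac{2^j}{j\,\theta^{-1}(2^j)}\le C\int_0^TA^2\,dt\le C .
\end{equation}
Now set $s_j=\theta^{-1}(2^j)$. Since $\theta^{-1}$ is increasing, the sum in
\eqref{sum} is at least
\[
c\int_{2^{j_0+1}}^{2^{n+1}}\frac{dy}{\theta^{-1}(y)\log y}
=c\int_{s_{j_0+1}}^{s_{n+1}}\frac{\nu(s)}{s^2\log\theta(s)}\,ds
\ge c\int_{s_{j_0+1}}^{s_{n+1}}\frac{\nu(s)}{s^2\log(e+s)}\,ds ,
\]
where the last inequality follows from \eqref{wprop}. By (V3), the last integral
tends to infinity with $n$. Therefore $n\le C$ and $Y(T)<2^{n+1}\le C$.
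\end{proof}

\section{Continuation and approximation}

Once the density is bounded, the remaining arguments follow known lines, see
\cite{HL16}. We give the details, since they are not stated there under our
assumptions.

\begin{lemma}\label{gradrho}
In the setting of Theorem \ref{apriori}, let $2<q<\infty$ and
$g:=1+\|\rho\dot u\|_q$. There is $m=m(q)>1$ such that
\begin{equation}\label{gradest}
\int_0^T\big(g^m+\sigma g^2\big)\,dt\le C,\qquad
\sup_{[0,T]}\|\nabla\rho\|_q\le C',\qquad \|\nabla^2u\|_q\le C'g,
\end{equation}
where $C'$ depends also on an upper bound for $\|\nabla\rho_0\|_q$.
\end{lemma}

\begin{proof}
By \eqref{aprioriest}, \eqref{trud} and \eqref{poinc}, we have
$\|\rho\dot u\|_{2q}\le C(B+Q)$. In particular $\int_0^T\sigma g^2\,dt\le C$.
Interpolating between $L^2$ and $L^{2q}$, with $\kappa=1/(q-1)$, we get
\[
\|\rho\dot u\|_q\le C\,\sigma^{-\frac{1-\kappa}2}\,
B^\kappa\big(\sqrt\sigma\,(B+Q)\big)^{1-\kappa}.
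\]
The power of $\sigma$ in front belongs to $L^{s}(0,T)$ for some $s>2$, and the
remaining product is bounded in $L^2(0,T)$. This gives the bound for $g$ in
$L^m(0,T)$ for some $m>1$.

By \eqref{ell}, \eqref{Abasic} and Morrey's inequality,
$\|F\|_\infty+\|\sd\|_\infty+\|\omega\|_\infty\le Cg$. Put $\Xi=\nu\nabla\rho$.
Differentiating $\sd=(F+P)/\nu$, and recalling that $P$ and $\lambda$ are of class
$C^1$ up to $\rho=0$, we find
\begin{equation}\label{D2u}
\|\nabla^2u\|_q\le C(\|\nabla\sd\|_q+\|\nabla\omega\|_q)\le Cg\,(1+\|\Xi\|_q).
\end{equation}
The field $\Xi$ is the gradient of $\int_0^\rho\nu(s)\,ds$, whose material
derivative is $-\rho(F+P)$. Hence
\[
\DD\Xi_j+\partial_ju_k\,\Xi_k=-\rho\,\partial_jF-\big(F+(1+\gamma)P\big)\partial_j\rho ,
\]
and therefore
\[
\ddt\log(e+\|\Xi\|_q)\le C(g+\|\nabla u\|_\infty).
\]
By \eqref{BKM} and \eqref{D2u}, the right hand side is at most
$Cg\log(e+g)\log(e+\|\Xi\|_q)$. The integral of $g\log(e+g)$ over $(0,T)$ is
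bounded, so Gronwall's lemma gives $\|\Xi\|_q\le C'$. The last bound in
\eqref{gradest} then follows from \eqref{D2u}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $(\rho,u)$ be the local smooth solution, defined on the maximal interval
$[0,T^*)$. For $T<T^*$, Theorem \ref{apriori} and \eqref{Abasic} give the upper
bounds in \eqref{mainest}. By \eqref{transp} we also have
$\theta(\rho)\ge\theta(\min\rho_0)-C$. Since $\theta'(s)\ge2\mu/s$, this gives the
lower bound.

It remains to show that $T^*=\infty$. Suppose not. The previous estimates are
uniform for $T<T^*$, and from now on the constants may depend on the solution. On
$I=[T^*/2,T^*)$ the density stays in a compact subset of $(0,\infty)$. By
\eqref{L4}, \eqref{aprioriest} and Lemma \ref{gradrho} with $q=4$,
\begin{equation}\label{contbounds}
\sup_I\big(\|\nabla\rho\|_4+\|\nabla u\|_4\big)
+\int_I\|\nabla u\|_\infty^2\,dt<\infty .
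\end{equation}
Dividing the momentum equation by $\rho$, we write it as
\[
\partial_tu+u\cdot\nabla u=\dv\big(a_1\nabla u\big)+\nabla(a_2\,\sd)
-(\nabla a_1\cdot\nabla)u+\sd\,\nabla a_3-\nabla a_4 .
\]
Here $a_1=\mu/\rho\ge c$, $a_2=(\mu+\lambda)/\rho>0$, and $a_3,a_4$ are smooth
functions of $\rho$. For each $k\ge2$ we have
$\|a_i\|_{H^k}\le C(1+\|\rho\|_{H^k})$. For $i+j\le k-1$, the Gagliardo--Nirenberg
inequalities give
\begin{equation}\label{GN}
\big\||\nabla^iv_1||\nabla^jv_2|\big\|_2
\le C\big(\|v_1\|_4\|v_2\|_{W^{k-1,4}}+\|v_1\|_{H^{k-1}}\|v_2\|_\infty\big).
\end{equation}
We differentiate both equations up to order $k$ and test them with the
corresponding derivatives of $\rho$ and $u$. We integrate by parts once in the
terms containing the $a_i$, when needed to avoid derivatives of $\rho$ of order
$k+1$. The products arising from the Leibniz rule are controlled by \eqref{GN},
with $v_2=\nabla u$ and $v_1$ one of $\nabla\rho$, $\nabla a_i$, $\nabla u$. For
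$E=1+\|\rho\|_{H^k}^2+\|u\|_{H^k}^2$ we obtain on $I$
\[
E'+c\|\nabla u\|_{H^k}^2\le C\big(\|\nabla u\|_{H^k}+\sqrt E\big)
\big(\|u\|_{W^{k,4}}+(1+\|\nabla u\|_\infty)\sqrt E\big).
\]
Since $\|u\|_{W^{k,4}}\le\varepsilon\|\nabla u\|_{H^k}+C_\varepsilon\|u\|_{H^k}$
for every $\varepsilon>0$, it follows that $E'\le C(1+\|\nabla u\|_\infty^2)E$. By
\eqref{contbounds}, $E$ is bounded on $I$ for every $k$. This contradicts the
maximality of $T^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vacuum}]
Let $\eta_n$ be standard mollifiers, and let $(\rho^n,u^n)$ be the global smooth
solution with data $\rho_0*\eta_n+1/n$ and $u_0*\eta_n$. These data satisfy
\eqref{data} with a common $M_0$, and the initial densities are bounded in
$W^{1,q}$. Fix $0<\tau<T$. By Theorem \ref{apriori} and Lemma \ref{gradrho},
$\rho^n$ is bounded in $L^\infty(0,T;W^{1,q})$ and $u^n$ is bounded in
$L^\infty(0,T;H^1)\cap L^m(0,T;W^{2,q})$, where $m>1$.

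The equations then show that $\partial_t\rho^n$ is bounded in $L^\infty(0,T;L^2)$
and that $\partial_t(\rho^nu^n)$ is bounded in $L^\infty(0,T;H^{-1})$. By
\eqref{poinc}, \eqref{L4} and \eqref{aprioriest}, the sequence
$\partial_tu^n=\dot u^n-u^n\cdot\nabla u^n$ is bounded in $L^2(\tau,T;L^2)$.

By the Aubin--Lions lemma and a diagonal argument, there is a subsequence along
which, for every $T$,
\begin{gather*}
\rho^n\to\rho\ \text{ uniformly on }\T\times[0,T],\qquad
u^n\to u\ \text{ in }L^2(0,T;L^4),\\
\rho^nu^n\to\rho u\ \text{ in }C([0,T];H^{-1}),\qquad
\nabla u^n\rightharpoonup\nabla u\ \text{ in }L^2(0,T;L^2).
\end{gather*}
This is enough to pass to the limit in \eqref{NS} in the sense of distributions,
and in the initial conditions. The bounds above carry over to $(\rho,u)$ by weak
lower semicontinuity. Hence $(\rho,u)$ has the regularity required in Definition
\ref{defstrong}, and the equations hold almost everywhere.
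\end{proof}

\end{document}
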